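# A Polynomial-Time Approximation Scheme for Minimum-Weight Triangulation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that, for any $n$ points in the plane and any fixed $\varepsilon>0$, computes in polynomial time a triangulation whose total edge length is at most $1+\varepsilon$ times the minimum. The best previous results were a quasi-polynomial-time approximation scheme and, in polynomial time, the factor $4.575$.

## 1. Introduction

Let $P$ be a set of $n$ points in the plane, not all on a line. The weight $w(T)$ of a triangulation $T$ of $P$ is its total edge length, and $\mathrm{OPT}$ is the minimum weight. Computing $\mathrm{OPT}$ was one of the open problems of Garey and Johnson [5], and Mulzer and Rote [9] proved it NP-hard.

In polynomial time, Plaisted and Hong [10] achieved the factor $O(\log n)$. Levcopoulos and Krznaric [8] achieved a very large constant, later reduced by Yousefi and Young [14]. Raghvendra and Wessels [11] obtained $21$, or $14$ in expectation. The best known factor is $4.575$, due to Azizeddin, Mahmoudkhan and Mohammadkhani [2].

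In 2006, Remy and Steger [12] obtained the factor $1+\varepsilon$ in time $n^{O(\log^8 n)}$ for fixed $\varepsilon$. Whether a polynomial-time approximation scheme exists has remained open. We show that it does.

**Theorem 1.** For every $\varepsilon\in(0,1/2]$, a triangulation of $P$ of weight at most $(1+\varepsilon)\mathrm{OPT}$ can be computed deterministically with $n^{O(1/\varepsilon^{28})}$ arithmetic operations.

We assume neither general position nor bounded spread, and we have not optimized the exponent.

**Method.** We follow the plan that da Fonseca [4] used to partition a simple polygon into few triangles. One rebuilds an optimal solution into a restricted form and searches for it by a dynamic program whose states are closed 1-chains with short descriptions. Soundness is a winding-number identity. Completeness follows by linking the pieces together and reading a derivation off the dual tree.

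In [4], a state consists of a boundary arc and three segments. Here it is built from a constant number of walks, each of which may have many vertices but is described by $O_\varepsilon(\log n)$ bits. The new work is to show that such walks suffice.

1. Optimizing rounded lengths, scale by scale, gives a near-optimal triangulation in which small and large triangles are locally separated by a constant number of convex chains (Section 4).
2. We cut it along randomly shifted lines, as in Arora's scheme [1] (Section 5).
3. We retriangulate along the cuts using shortest paths, pinned at $O_\varepsilon(\log n)$ vertices that cost $O_\varepsilon(1)$ bits each on average (Section 6).

Building a triangulation scale by scale on nested grids also appears in [11, 12]. Our grids and random choices occur only in the analysis.

**Parameters.** All constants hidden in $O(\cdot)$ are absolute. We use:

- $M=\lceil C_0/\varepsilon\rceil$ for a large constant $C_0\ge 8$, and $K=M^6$;
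- a power of two $\delta=\Theta(\varepsilon/(KM))$, with a small enough constant and $\delta\le 1/8$;
- the power of two $k$ with $\log_2 n\le k<2\log_2 n$.

Let $t_0$ be a power of two smaller than every distance in $P$. Let $t_1$ be the power of two in $[2\operatorname{diam}P,\,4\operatorname{diam}P)$. A *scale* is a power of two in $[t_0,2t_1]$. A *$t$-square* is an axis-parallel square of side $t$.

## 2. Preliminaries

A *polygon* is a bounded, simply connected open region with polygonal boundary. We regard it as cut open along its boundary, so one point may occur as several *corners*. Every occurrence of an input point on the boundary is a corner, even if its angle is $\pi$. We use the following standard facts [3, 6, 7].

- **(G1)** Any set of noncrossing diagonals extends to a triangulation. With $N$ corners, a triangulation has $N-2$ triangles.
- **(G2)** Two corners are joined by a unique locally shortest path, their *geodesic*. It is simple and computable in polynomial time. It stays in any subpolygon cut off by diagonals that contains both corners.
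- **(G3)** The geodesic joining the ends of a boundary arc is the *lid* of the arc. The region between the arc and its lid is the *cap*, which may be empty or disconnected. If two arcs are nested or edge-disjoint, their lids do not cross, and their caps are nested or disjoint, respectively.

**Hull paths.** Let $D$ be the union of two sets, each an intersection of three closed half-planes. A *hull path* is a path between input points along the boundary of $\operatorname{conv}(P\cap D)$, subdivided at all input points on it. This includes single points, single edges and the whole boundary of $\operatorname{conv}P$.

Half-planes cut $P$ in $O(n^2)$ ways, so all hull paths can be listed in polynomial time. Subpaths of hull paths are hull paths. A line avoiding $P$ crosses at most two edges of a hull path.

**Combs.** A *comb* is a polygon with corners $x=q_0,q_1,\dots,q_m,q_{m+1}=y$ such that $q_1,\dots,q_m$ lie strictly on one side of the line $xy$ and are joined to the *base* $xy$ by noncrossing segments in the closed polygon. These segments are the *legs*, and they pass through no other corners. The next fact is due to Toussaint and Avis [13].

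**Lemma 2.** If the angle at $q_i$ is less than $\pi$, where $1\le i\le m$, then the triangle $q_{i-1}q_iq_{i+1}$ can be cut off. If $m>1$, a comb remains.

*Proof.* Give $x$ and $y$ trivial legs. The legs of $q_{i-1}$ and $q_{i+1}$ cut out a polygon whose corners are $q_{i-1},q_i,q_{i+1}$ and the feet of these legs. The feet lie on the base line, so the triangle contains no corner of this polygon other than its own. Hence it is an ear, and the other legs avoid its interior. ∎

**Sleeves.** Let $s$ be a line avoiding $P$. A *sleeve* $\sigma$ along $s$ is the polygon formed by $m\ge1$ consecutive triangles that $s$ crosses in some triangulation. Its *rungs* are the crossed edges $a_0b_0,\dots,a_mb_m$. The *upper* corners $a_i$ lie on one side of $s$ and the *lower* corners $b_i$ on the other. A corner is *inner* if it is not on the first or last rung.

The *hourglass* $H(\sigma)$ is bounded by the two end rungs, the geodesic from $a_0$ to $a_m$, and the geodesic from $b_0$ to $b_m$.

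**Lemma 3.**

(a) $H(\sigma)$ is obtained from $\sigma$ by repeatedly cutting off inner corners of angle less than $\pi$, in any order.

(b) Each of the two geodesics is a union of at most two hull paths.

(c) If $I\subseteq\sigma$ is a sleeve along $s$, every corner of $I$ that is a corner of $H(\sigma)$ is a corner of $H(I)$.

*Proof.* The line $s$ splits $\sigma$ into two combs, so the cuts are possible by Lemma 2. When none is left, both sides are locally shortest. This proves (a). Making the cuts in $I$ first proves (c).

For (b), consider the upper comb after the cuts. Its inner corners have angles $\pi+\tau_i$ with $\tau_i\ge0$, and it has at most four other corners. The angle sum gives $\sum\tau_i<2\pi$. So the geodesic splits into at most two parts, each turning by less than $\pi$.

A straight part is a hull path. Any other part is a convex arc; let $C$ be its convex hull. The arc, the legs at its ends and a piece of the base bound a polygon $E$ whose closure contains no input points except those on the arc. Replacing the arc by its chord gives a simple quadrilateral $D$ with $\partial D=\partial E+\partial C$. Comparing winding numbers gives $D=\overline E\cup C$. Hence $\operatorname{conv}(P\cap D)=C$. ∎

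## 3. The algorithm

Let $c$ be a large constant. For an integer $m\le 2n$, call a set of integers in $[0,m]$ *sparse* if it is a union of

- at most two arbitrary integers, and
- for each $j=1,\dots,\log_2k$, at most $cK2^j$ multiples of $\lceil m2^j/k^2\rceil$.

An *admissible walk* is a hull path, or a walk obtained as follows.

1. Take a polygon $H$ that is a face of a plane graph formed by at most six hull paths.
2. Take two directed boundary arcs of $H$, and number the corners of each from $0$.
3. Take a sequence of at most $cKk$ corners of these arcs. On each arc, the numbers used must be nondecreasing and form a sparse set.
4. Join consecutive corners of the sequence by geodesics in $H$.

In particular, any geodesic between two corners of an hourglass is admissible.

**Lemma 4.** The admissible walks can be listed in time $n^{O(K)}$.

*Proof.* There are $n^{O(1)}$ choices for $H$, the arcs, $m$ and the arbitrary integers.

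Put $i=\log_2k-j$. For this $j$, we choose at most $a=cKk/2^i$ elements from $N\le k2^i+1$ multiples. There are at most $\binom{N+a}{a}=2^{O(a(i+1))}$ ways to do so. Since $\sum_i(i+1)2^{-i}=O(1)$, all $j$ together give $2^{O(Kk)}=n^{O(K)}$ choices.

Given the two sets, two bits per term determine the sequence: which arc to use, and whether to repeat its previous number or advance to the next. ∎

Let $\mathcal G$ be the set of plane graphs that are unions of at most $Q$ admissible walks, where $Q=\Theta(K/\delta^2)$ with a large enough constant. A *state* is the oriented boundary $\partial f$, regarded as a 1-chain, of a bounded face $f$ of a graph in $\mathcal G$. The value $V(\gamma)$ of a state $\gamma$ is the least of the following options, or $\infty$ if none applies:

- the perimeter of $\Delta$, if $\gamma=\partial\Delta$ for a closed triangle $\Delta$ whose only input points are its three vertices;
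- $\sum_iV(\partial f_i)$, if $\gamma=\sum_i\partial f_i$ for two or more bounded faces $f_i$ of a single graph in $\mathcal G$.

In the second option, winding numbers show that the $f_i$ partition the region enclosed by $\gamma$. They are therefore determined by $\gamma$ and the graph, and they have smaller area. We evaluate the states in order of area and output the triangles that attain $V(\partial\operatorname{conv}P)$. This takes time $n^{O(KQ)}=n^{O(1/\varepsilon^{28})}$.

**Soundness.** The boundaries of the output triangles sum to $\partial\operatorname{conv}P$. By winding numbers, the triangles tile $\operatorname{conv}P$. They contain no input points except their vertices, so they form a triangulation of $P$. Their total perimeter is twice its weight minus the perimeter of $\operatorname{conv}P$.

It remains to construct a near-optimal triangulation that the recurrence can derive.

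## 4. A triangulation that is simple at every scale

**Proposition 5.** There is a triangulation $T$, with a scale $\lambda(\Delta)\in(t_0,t_1]$ for each of its triangles, satisfying the following.

(a) $w(T)\le\mathrm{OPT}/(1-\varepsilon)$, $\operatorname{diam}\Delta\le\lambda(\Delta)$, and $\Lambda:=\sum_\Delta\lambda(\Delta)\le 8M\cdot\mathrm{OPT}$.

(b) For each scale $t$ there is a family $\mathcal H_t$ of hull paths in $T$, each of diameter at most $t$, such that:

- every $t$-square meets $O(K)$ of them;
- each of their edges is a side of a triangle with $\lambda>t$;
- they contain every edge between a triangle with $\lambda\le t$ and one with $\lambda>t$;
- they contain every vertex of a triangle with $\lambda>t$.

### 4.1 Construction and proof of (a)

For each scale $t\le t_1$, take a square grid with cell side $\rho_t=t/(2M)$. Choose the grids nested and in generic position: no input point lies on a grid line, and no line through two input points contains a grid vertex.

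A segment $e$ between input points is *$t$-long* if at least $M$ full rows, or at least $M$ full columns, lie strictly between the cells of its endpoints. Otherwise it is *$t$-short*. Long segments have length more than $t/2$, and short ones have length at most $t$. A $t$-short segment is also $2t$-short.

Let $d_t(e)$ be the distance between the cells of the endpoints of $e$, and put
$$\omega_t(e)=\max\{(1-\varepsilon)|e|,\ d_t(e)-\rho_t\}.$$
Then $(1-\varepsilon)|e|\le\omega_{2t}(e)\le\omega_t(e)\le|e|$. Since $d_t(e)\ge|e|-3\rho_t$,
$$|e|\ge4\rho_t/\varepsilon\quad\Longrightarrow\quad\omega_t(e)=d_t(e)-\rho_t\ge|e|-4\rho_t.\tag{1}$$
For a $t$-long edge, (1) applies at both $t$ and $2t$. Hence $\omega_{2t}(e)\le\omega_t(e)-\rho_t$.

Let $T_{t_0}$ minimize $\omega_{t_0}$ over all triangulations. Let $T_{2t}$ minimize $\omega_{2t}$ over the triangulations that contain all $t$-short edges of $T_t$. Put $T=T_{t_1}$. If $T_t$ has $L_t$ long edges, then
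$$\omega_{2t}(T_{2t})\le\omega_{2t}(T_t)\le\omega_t(T_t)-\rho_tL_t.$$
Since $\omega_{t_0}(T_{t_0})\le\mathrm{OPT}$, we get $(1-\varepsilon)w(T)\le\mathrm{OPT}$ and $\sum_t\rho_tL_t\le\mathrm{OPT}$.

Let $\lambda(\Delta)$ be the least $t$ for which all sides of $\Delta$ are $t$-short edges of $T_t$. The triangles of $T$ with $\lambda\le t$ are exactly the triangles of $T_t$ with no long side. All triangulations of $P$ have equally many triangles, so at most $2L_t$ triangles have $\lambda>t$. Thus $\Lambda\le\sum_t 2t\cdot2L_t\le8M\cdot\mathrm{OPT}$, which proves (a).

### 4.2 An exchange lemma

Fix $t<t_1$, and write $\rho=\rho_t$ and $\omega=\omega_t$.

Take a long edge of $T_t$ and one of its endpoints $p$. By symmetry, suppose that the edge goes upward from $p$ and spans at least as many rows as columns. Number the rows so that $p$ lies in row $0$. Let $c_0,\dots,c_{N+1}$ be the cells that the edge visits, from the cell of $p$ to its first cell in row $M+1$.

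We call this sequence a *corridor*. The common sides of its consecutive cells are its *gates*. A corridor starting at $c_0$ is determined by its axis direction and by the way a line splits $O(M^2)$ nearby grid vertices. So $O(M^4)$ corridors start at each cell.

Fix a corridor. A *through-edge* is an edge of $T_t$ that crosses all its gates. A through-edge is long. It has a *back* endpoint in a row $\le0$ and a *front* endpoint in a row $\ge M+1$.

**Lemma 6.** There are no distinct $x,y\in P$ in $c_0\cup\dots\cup c_N$ such that the open segment $xy$ avoids $P$, crosses at least one edge of $T_t$, and crosses only through-edges.

*Proof.* Suppose there are. We replace the crossed edges by edges of smaller total $\omega$-weight. Only long edges are removed, so this contradicts the choice of $T_t$.

*Estimates.* Every through-edge $f$ has $\omega(f)\ge(M-1)\rho$. Moreover,
$$\omega(g)\le\omega(f)\ \text{ if both ends of $g$ lie in cells visited by $f$,}\qquad\text{and}\qquad\omega(xy)<\omega(f).\tag{2}$$
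This is clear if $|g|<4\rho/\varepsilon\le M\rho/2$. Otherwise apply (1): the row and column gaps of $g$ are at most those of $f$, and the row gap of $xy$ is strictly smaller.

Take the portion of one through-edge between the first and last gates. Let $o$ be its midpoint and $2R\ge M\rho$ its length. Every through-edge passes within $2\rho$ of each of $o,x,y$. The directions of any two through-edges differ by $O(1/M)$.

Put $\xi(z)=|oz|$ if $z$ projects ahead of $o$ on the chosen edge, and $\xi(z)=-|oz|$ otherwise. Then:

- $|zz'|=|\xi(z)-\xi(z')|\pm O(\rho)$ whenever $z$ and $z'$ lie within $2\rho$ of a common through-edge.
- Front endpoints have $\xi\ge R-O(\rho)$, and back endpoints have $\xi\le-R+O(\rho)$. Also $|\xi(x)|,|\xi(y)|\le R+O(\rho)$.
- Two front endpoints $q,q'$ subtend less than $60^\circ$ at $o$, so $|qq'|\le\max(|oq|,|oq'|)$. The same holds for back endpoints.

*The new edges.* Delete the crossed edges and insert $xy$. This creates two combs with base $xy$. Consecutive crossed edges share an endpoint, so one comb contains all the front endpoints and the other all the back endpoints. We treat the front comb $x,q_1,\dots,q_m,y$; the other is symmetric.

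Using Lemma 2, repeatedly cut off the corner farthest from $o$ among those $q_i$ whose angle is less than $\pi$. Such a corner exists, since a polygon has at least three angles less than $\pi$. The farthest point of a polygon from $o$ is a corner with such an angle. So when $q$ is cut, every remaining $q'$ satisfies
$$|oq'|\le\max(|oq|,|ox|,|oy|)\le|oq|+O(\rho).\tag{3}$$

We charge each of the $m-1$ new diagonals to a corner. Below, $f$ is any deleted edge at the charged corner.

- A diagonal $xq_i$ or $yq_i$ is charged to $q_i$. Its weight is at most $\omega(f)$ by (2).
- A diagonal $q_iq_j$ is charged to the corner $q$ whose removal created it. By (3), its length is at most $|oq|+O(\rho)\le|f|-R+O(\rho)\le\omega(f)$.

A corner adjacent to $x$ or $y$ stays so until it is cut, so it receives no charge of the second kind. Hence only the last corner $q^*$ can be charged twice, namely for $xq^*$ and $yq^*$.

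In that case $q^*\ne q_1$, and $q_1$ is uncharged. Move the charge for the shorter of these two diagonals to $q_1$. Let $f$ be any deleted edge at $q_1$. By (3), the length of this diagonal is at most
$$\xi(q_1)-\max(\xi(x),\xi(y))+O(\rho)\ \le\ \xi(q_1)-\min(\xi(x),\xi(y))-|xy|+O(\rho)\ \le\ \omega(f)-|xy|+C\rho,$$
for an absolute constant $C$. Now each corner is charged at most once, and each comb has one uncharged corner.

*The total.* The deleted edges form a tree on the corners of the two combs other than $x$ and $y$, since each edge after the first introduces one new corner. Root this tree at one uncharged corner, and charge $xy$ to the other. Match each new edge with the parent edge of the corner it is charged to. This is a bijection from new edges to deleted edges.

If $xy$ is matched with $f_0$, the total change in weight is at most
$$\omega(xy)-\omega(f_0)+2\max(0,\,C\rho-|xy|).$$
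If $|xy|\ge C\rho$, this is negative by (2). Otherwise it is at most $3C\rho-(M-1)\rho<0$. ∎

### 4.3 Proof of Proposition 5(b)

Order the through-edges of a corridor along its gates. A *run* is a maximal sequence in which consecutive through-edges bound a common triangle.

*There are at most two runs.* Let $e$ end a run, and let $e'$ be the next through-edge. The first and last gates both enter the triangle beyond $e$. If they left it through the same side, that side would be a through-edge extending the run. So they leave through different sides. The third vertex of the triangle then lies between these two gates and between $e$ and $e'$, hence in $c_1\cup\dots\cup c_N$.

A run with through-edges on both sides would therefore have two such vertices $x$ and $y$. Both lie in the convex quadrilateral bounded by the extreme gates and the extreme through-edges. So $xy$ crosses exactly the edges of the run, contradicting Lemma 6.

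Call a through-edge a *home edge* if its back endpoint lies in $c_0$.

*The home edges of a run are consecutive.* Otherwise take two successive home edges with other edges between them. Let $x,y$ be their back endpoints and $x',y'$ their crossings with the first gate. The edges between them enter the quadrilateral $xx'y'y\subseteq c_0$ through $x'y'$ and do not end in it. Hence $x\neq y$, and $xy$ crosses exactly these edges. This contradicts Lemma 6.

So the home edges of a run, if there are at least two, are the rungs of a sleeve along the line of the first gate. Its back side lies in $c_0$. This side has no inner corner of angle less than $\pi$, since the diagonal cutting off such a corner would contradict Lemma 6. By Lemma 3, it is a union of at most two hull paths.

For each run of each corridor that has home edges, put into $\mathcal H_t$:

- this back side, which may be a single vertex;
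- the short sides of the triangles incident to the first or last home edge.

A $t$-square meets paths from $O(M^2)$ starting cells, hence $O(M^6)=O(K)$ paths.

Every edge of these paths is a short side of a triangle of $T_t$ that has a long side. Conversely, such a short side shares an endpoint $p$ with a long side, which is a home edge of its corridor from $p$. The triangle either lies between two home edges of a run or is incident to the first or last one. In both cases the short side is covered. All endpoints of long edges are covered too.

The triangles of $T_t$ with a long side cover the same region as the triangles of $T$ with $\lambda>t$, so (b) follows. For $t\ge t_1$, take $\mathcal H_t=\emptyset$. ∎

## 5. Random cuts

Choose $X$ and $Y$ independently and uniformly in $[0,2t_1/\delta)$. For a scale $u$, the *$u$-mesh* consists of the lines $x\in X+u\mathbb Z$ and $y\in Y+u\mathbb Z$. For $t\le t_1$, the *cut lines of scale $t$* are
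$$x\in X+(t/\delta)(2\mathbb Z+1)\qquad\text{and}\qquad y\in Y+(t/\delta)(2\mathbb Z+1).$$
Cut lines of scale at least $u$ belong to the $u$-mesh, and parallel ones are at least $u/\delta$ apart. Almost surely no mesh line meets $P$.

Process the cut lines that meet $\operatorname{conv}P$ in order of nonincreasing scale. For a line $s$ of scale $t$, walk through the triangles of $T$ that it crosses. At a triangle $\Delta$, act as follows.

1. If $\lambda(\Delta)>t$, pass over it.
2. Otherwise, if $\Delta$ is unclaimed, $s$ *claims* it.
3. Otherwise $\Delta$ was claimed by an earlier line $h$, which is perpendicular to $s$ because $\operatorname{diam}\Delta\le t$. Consider the *stretch* of $h$ containing $\Delta$, meaning the maximal sequence of consecutive triangles along $h$ claimed by $h$. Let $\Delta'$ be the last triangle along $s$ that belongs to this stretch and has $\lambda\le t$. *Jump* to $\Delta'$ and continue after it. We call $\Delta$ and $\Delta'$ the *ends* of the jump.

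Define the *raised level* $\ell(\Delta)$ as the maximum of:

- $\lambda(\Delta)$;
- $2t$, if $\Delta$ is an end of a jump of a line of scale $t$;
- $2u$, if $\Delta$ is claimed by a line $s$ of scale at least $u$, and $\Delta\cap s$ meets a perpendicular line of the $u$-mesh.

Let $s$ have scale $t$. A *cut sleeve of scale $t$* is a maximal sequence of consecutive triangles along $s$ that are claimed by $s$ and have $\ell\le t$. Distinct cut sleeves share no triangle. For $u\le t$, a *$u$-window* of a cut sleeve is a maximal sequence of its consecutive triangles with $\ell\le u$.

**Lemma 7.**

(a) A $u$-window meets its line in a segment of length at most $u$ and has diameter at most $3u$. The triangles just before and after it on the line, if any, have $\ell>u$.

(b) Let $s$ have scale at least $u$. Let $\Delta$ be claimed by $s$, or be next along $s$ to a triangle claimed by $s$. If $\lambda(\Delta)\le u<\ell(\Delta)$, then $\Delta$ meets a $u$-mesh line perpendicular to $s$.

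(c) Every $u$-square meets $O(K)$ triangles with $\lambda\le u<\ell$, and $O(K)$ $u$-windows.

(d) Let $B_t$ be the union of the complement of the interior of $\operatorname{conv}P$, the closed triangles with $\ell>t$, and the closed segments in which cut sleeves of scale at least $t$ meet their own lines. Every component of $\mathbb R^2\setminus B_t$ has diameter $O(t/\delta)$.

*Proof.* By construction, a triangle just before or after a stretch of a line of scale $t$ either has $\lambda>t$ or is an end of a jump of that line. In the second case it meets an earlier, perpendicular cut line. This observation and the definition of $\ell$ give (a) and (b).

(c) We first show that a line $s$ of scale $t$ makes $O(K)$ jumps at any one line $h$. Different jumps use different stretches of $h$. Each of these stretches contains a triangle with $\lambda\le t$ that meets $s$.

Along $h$, between two such triangles, there is a triangle next to one of the two stretches. It meets $h$ within distance $t$ of $s$. Either its level $\lambda$ exceeds the scale of $h$, or it meets a line processed before $h$ and parallel to $s$. Such a line is at distance at least $8t$ from $s$. In both cases this triangle has $\lambda>t$. So between the two triangles, $h$ crosses an edge of $\mathcal H_t$ within distance $t$ of $s$. There are $O(K)$ such crossings.

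A triangle with $\lambda\le u<\ell$ has diameter at most $u$ and was raised because of cut lines of scale at least $u$ that meet it. Only $O(1)$ such lines, and $O(1)$ vertices of the $u$-mesh, lie near a $u$-square. This proves the first bound.

An end rung of a $u$-window is a hull edge, an edge of $\mathcal H_u$, or a side of a triangle with $\lambda\le u<\ell$. Each of the $O(1)$ nearby lines crosses $O(K)$ such edges near the square. This proves the second bound.

(d) For $t=2t_1$ this is trivial. Otherwise let $s$ be a cut line of scale $t$. Outside its jumps, $s$ lies in $B_t$. Reroute each jump: go within $\Delta$ to $h$, along $h$ to $\Delta'$, and within $\Delta'$ back to $s$. Both ends have $\ell>t$. Each triangle of the stretch has $\ell>t$ or lies in a cut sleeve of $h$. So the rerouted curve lies in $B_t$, and it stays within distance $t$ of $s$. Such curves occur at spacing $2t/\delta$ in both directions. ∎

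## 6. Retriangulating the cut sleeves

### 6.1 Construction

Fix a cut sleeve $\sigma$ of scale $t$ with $m$ triangles. Call the corners of $H(\sigma)$ *survivors*, and number them from $0$ along each side.

A natural attempt is to insert the hourglass of every window. But survivors might then receive long edges for lines of every scale, which would lose a factor $\log n$. We avoid this by pinning the geodesics at a few survivors.

**Pins.** For each scale $u$ with $t/k\le u<t$, put
$$g_u=\lceil mt/(uk^2)\rceil.$$
On each side of each $u$-window $W$, take the first and the last survivor whose number is divisible by $g_u$, if there are any. For each survivor taken, *mark* one rung of $W$ incident to it, and call the survivor the *pin* of that rung. Also mark the end rungs of $\sigma$, with pins $a_0$ and $a_m$. If a rung is marked several times, keep one of its pins.

By Lemma 7(a,c), $\sigma$ has $O(Kt/u)$ $u$-windows. So there are $O(Kk)$ pins, and their numbers on each side form a sparse set. Therefore *the walk along geodesics through any consecutive pins is admissible*.

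**Pieces and caps.** The marked rungs split $\sigma$ into *blocks*. For every scale $u\le t$, they split the $u$-windows into *$u$-pieces*.

Let a piece have end rungs $a_ib_i$ and $a_jb_j$. Its *upper arc* runs along its boundary from $a_i$ to $a_j$. At each end whose rung is marked with a lower pin, the arc is extended along that rung to the pin. The *lower arc* is defined symmetrically.

Within a block, any two arcs of pieces, of any scales, are nested or edge-disjoint. By (G1) and (G3), the block has a triangulation containing all their lids. Choose one for each block of each cut sleeve, and leave the rest of $T$ unchanged. This defines a triangulation $T'$ of $P$.

The two caps of a piece lie in that piece, by (G2). The rest of the piece is its *core*. If both end rungs are marked, the two lids coincide and the core is empty. Thus only the first and last pieces of a window can have a core. Every corner of a core lies on a lid.

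### 6.2 Cost

For a scale $u<t$, let $A_u$ be the number of triangles of $\sigma$ with $\ell>u$. Let $D_u$ be the number of non-survivors that are inner corners of some $u$-window $W$ of $\sigma$ and are corners of $H(W)$.

**Lemma 8.** The new triangles in $\sigma$ have total perimeter
$$O\Big(\sum_{u<t}u\,(A_u+D_u)+Kmt/k\Big).$$

*Proof.* Let $\nu_u$ be the number of new triangles contained in no $u$-window. There are no $t_0$-windows, and $\sigma$ is itself a $t$-window. So by Lemma 7(a), the total perimeter is $O(\sum_{u<t}u\nu_u)$.

Since $\nu_u\le m$, the scales $u<t/k$ contribute $O(mt/k)$. Now let $t/k\le u<t$. If $A_u=0$, then $\nu_u=0$. Otherwise there are at most $2A_u$ $u$-windows.

Consider a piece of a $u$-window $W$ that has an unmarked end. The ends of its lids are pins or endpoints of end rungs of $W$. By Lemma 3(c) they are corners of $H(W)$. By (G2), so are all corners on the lids.

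By the choice of marks, the piece contains at most $g_u$ survivors on each side. Every other corner on its lids is counted in $D_u$ or is one of the at most four end corners of $W$. Any triangulation of the core has at most as many triangles as there are corners on the lids.

By (G1), the new triangles in the caps of $W$, together with triangulations of its cores, are as many as the old triangles of $W$. Each window has at most two cores, so
$$\nu_u\le A_u+2D_u+\sum_W(4g_u+8)\le 25A_u+2D_u+O\Big(\frac{Kt}{u}\cdot\frac{mt}{uk^2}\Big).$$
Multiply by $u$ and sum over $u\ge t/k$. The last term gives a geometric series with sum $O(Kmt/k)$. ∎

**Lemma 9.** $\mathbb E[w(T')]\le w(T)+O(\delta K\Lambda)$.

*Proof.* We sum Lemma 8 over the horizontal cut lines; vertical lines are symmetric.

Let $s$ be any horizontal line avoiding $P$. Its *items* are the triangles and the corners of the sleeve formed by all triangles of $T$ that $s$ crosses. We give each item a size $\kappa$.

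- For a triangle, $\kappa=\lambda(\Delta)$.
- For a corner $v$, $\kappa$ is the least scale for which there is a sleeve $I$ along $s$ such that $|I\cap s|\le\kappa$, all triangles of $I$ have $\lambda\le\kappa$, and $v$ is a corner of $I$ but not of $H(I)$. If there is no such sleeve, $\kappa=\infty$.

These sizes depend only on $T$ and the position of $s$. In particular, they do not depend on the scale that $s$ receives.

Condition on $Y$, and suppose that $s$ is a cut line of scale $t$. We claim that, over the cut sleeves of $s$, an item is counted in $A_u$ or $D_u$ only if $\kappa\le t$, and then with probability at most $\min(1,3\kappa/u)$ over $X$.

For a triangle, this follows from Lemma 7(b). Now let a corner $v$ be counted in $D_u$, through a window $W$ of a cut sleeve $\sigma$. The sleeve $\sigma$ shows that $\kappa\le t$. Suppose $u\ge\kappa$, and let $I$ be a fixed sleeve witnessing $\kappa$.

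Since $v$ is a corner of $H(W)$ but not of $H(I)$, Lemma 3(c) gives $I\not\subseteq W$. The two sleeves share the triangles at $v$. So $I$ contains the triangle just before or just after $W$. By Lemma 7(a), that triangle has $\lambda\le u<\ell$. By Lemma 7(b), $I$ meets a vertical line of the $u$-mesh. Since $I$ has width at most $3\kappa$, the claim follows.

An item is counted at most once for each $u$. Its expected contribution is therefore at most
$$\sum_{u<t}\min(u,3\kappa)=O\big(\kappa(1+\log(t/\kappa))\big).$$

Now average over $Y$. Horizontal cut lines of scale $t$ have density $\delta/(2t)$, and
$$\sum_{t\ge\kappa}\frac{\delta}{2t}\,\kappa\,\big(1+\log(t/\kappa)\big)=O(\delta).$$
So all items together contribute $O(\delta)$ times the integral, over the height of $s$, of the number of items on $s$. This integral is $O(\sum_\Delta\operatorname{diam}\Delta)=O(\Lambda)$.

Finally, consider the terms $Kmt/k$. Cut sleeves of scale $t$ contain only triangles with $\lambda\le t$, and $T$ has at most $2n$ triangles. The expected sum of these terms is at most
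$$\sum_t\frac{\delta}{2t}\cdot\frac{Kt}{k}\sum_{\lambda(\Delta)\le t}\lambda(\Delta)\ \le\ \frac{\delta K}{k}\sum_{t\le t_1}\min(\Lambda,2nt).$$
Since $t_1\le4\operatorname{diam}P\le4\Lambda$, the last sum is $O(\Lambda\log n)=O(\Lambda k)$. ∎

By Proposition 5(a) and the choice of $\delta$, we can now fix $X$ and $Y$ so that
$$w(T')\le\frac{\mathrm{OPT}}{1-\varepsilon}+\varepsilon\,\mathrm{OPT}\le(1+3\varepsilon)\mathrm{OPT}.\tag{4}$$

## 7. The dynamic program derives $T'$

Fix a scale $t$, and call a cut sleeve *active* if its scale is at least $t$. Let $\Omega_t$ be the union of the triangles of $T$ with $\ell\le t$. Inactive cut sleeves lie in $\Omega_t$.

Let $F_t$ be the set of triangles of $T'$ that lie in a cap of a $t$-piece, or lie in $\Omega_t$ outside all active sleeves. These triangles cover $\Omega_t$ minus the cores of the $t$-pieces.

Let $\mathcal Z_t$ consist of the following walks.

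- **(i)** The boundary of $\operatorname{conv}P$, the paths of $\mathcal H_t$, and the sides of the triangles with $\lambda\le t<\ell$. We delete any of their edges that are not in $T'$, keeping the endpoints.
- **(ii)** For each $t$-window, the lids of its pieces. The lids of those pieces with both ends marked are concatenated into one walk.

An edge of $T'$ is *$t$-open* if it has triangles of $F_t$ on both sides and lies on no walk of $\mathcal Z_t$. A *$t$-part* is a maximal set of triangles of $F_t$ connected across $t$-open edges.

**Lemma 10.**

(a) The walks of $\mathcal Z_t$ are admissible and lie in $T'$, and every $t$-square meets $O(K)$ of them. They contain every edge with a triangle of $F_t$ on exactly one side, and every vertex of a triangle of $T'$ outside $F_t$.

(b) For $t\le t_1$, we have $F_t\subseteq F_{2t}$, and every $t$-open edge is $2t$-open.

(c) Every $t$-part has diameter $O(t/\delta)$.

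*Proof.* (a) An edge deleted from a path of $\mathcal H_t$ is a rung of a cut sleeve that contains a triangle with $\lambda>t$. So this sleeve has scale greater than $t$. The path meets at most two cut lines of such scales, so it loses at most four edges.

Each window contributes one walk through consecutive pins and at most four geodesics of its own hourglass. Admissibility and the count now follow from Proposition 5(b) and Lemma 7(c).

The boundary of $\Omega_t$ is covered by the walks of type (i). The boundary of a core consists of parts of lids and of end rungs of windows, and those rungs lie on the boundary of $\Omega_t$. This proves the statement about edges.

A vertex of a triangle outside $F_t$ lies in the closure of a core or of a triangle of $T$ with $\ell>t$. So it lies on a lid or on a walk of type (i).

For (b) and (c), we use a criterion for lying on a lid. Let $C$ be a cap in a block, and let $e$ be an edge of the triangulated block. Say that a side of $e$ *belongs to $C$* if the triangle on that side lies in $C$. For the outer side of a boundary edge of the block, this means instead that $e$ lies on the arc of $C$. Modulo 2, the boundary of $C$ is its arc plus its lid, and the lid is a simple path. Hence
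$$e\text{ lies on the lid of }C\iff\text{exactly one side of }e\text{ belongs to }C.\tag{5}$$

(b) Caps are nested across scales, and sleeves that become inactive lie in $\Omega_{2t}$. So $F_t\subseteq F_{2t}$.

Let $e$ be $t$-open. Both sides of $e$ lie in $\Omega_t$, so $e$ is on no walk of type (i) in $\mathcal Z_{2t}$. Suppose $e$ is an edge of a block in a sleeve of scale at least $2t$. An adjacent triangle in this block lies in a cap $C$ of a $t$-piece. By (5), both sides of $e$ belong to $C$. So both belong to the cap at scale $2t$ whose arc contains that of $C$, and neither belongs to any other cap at that scale. By (5) again, $e$ is on no lid at scale $2t$.

(c) Give each triangle of $F_t$ a *shadow*. For a triangle in the upper cap of a $t$-piece, the shadow is the part of the interior of the piece strictly on the upper side of its line. Lower caps are treated symmetrically. Any other triangle has its own interior as its shadow.

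Shadows are connected and avoid $B_t$. Each triangle lies within distance $3t$ of its shadow. By Lemma 7(d), it suffices to connect the two shadows at a $t$-open edge $e$ without meeting $B_t$.

If $e$ is interior to a block of an active sleeve, then by (5) both triangles lie in the same cap and have the same shadow. Otherwise, for each of the two triangles that lies in a cap, (5) shows that $e$ is on the arc of that cap. There are two cases.

- *The edge $e$ is a rung of an active sleeve.* Then it is marked. By Lemma 7(a), it is not an end rung of the sleeve. Its pin determines whether it lies on upper or on lower arcs, so both caps are of the same kind. One half of $e$ joins their shadows.
- *The edge $e$ is not such a rung.* Then its relative interior avoids $B_t$ and borders both shadows. ∎

**Lemma 11.** For every $t$-part $S$, the chain $\partial S$ is a state, and $V(\partial S)$ is at most the total perimeter of the triangles of $S$.

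*Proof.* We use induction on $t$. There are no $t_0$-parts.

By Lemma 10(a,c), $S$ is a face of the union of the $O(K/\delta^2)$ walks of $\mathcal Z_t$ that meet its closure. So $\partial S$ is a state. Add the $O(K/\delta^2)$ walks of $\mathcal Z_{t/2}$ that meet its closure, and call the resulting graph $G$. It is plane because it lies in $T'$. By the recurrence, it suffices to prove the bound for each face $f$ of $G$ inside $S$.

If $f$ contains a triangle of $F_{t/2}$, then $f$ is a $(t/2)$-part by Lemma 10(a,b), and induction applies.

Otherwise all vertices of the triangles in $f$ lie on $G$, by Lemma 10(a). As long as some edge of $T'$ inside $f$ joins two components of $G$, add it to $G$. This adds $O(K/\delta^2)$ edges and splits no face. Every remaining edge inside $f$ now closes a cycle with $G$. So the triangles of $f$, joined across these remaining edges, form a tree.

Root this tree. The triangles of any rooted subtree form a face of $G$ plus at most one edge. Adding the sides of its top triangle splits this face into that triangle and the faces of the child subtrees. All these graphs belong to $\mathcal G$, by the choice of $Q$. Induction on the subtrees gives the bound for $f$. ∎

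**Proof of Theorem 1.** At $t=2t_1$, no sleeve is active and every triangle has $\ell\le t$. So $\mathcal Z_t$ is just the boundary of $\operatorname{conv}P$, and all of $T'$ is a single part. By Lemma 11 and soundness, the algorithm returns a triangulation of weight at most $w(T')$. By (4), this is at most $(1+3\varepsilon)\mathrm{OPT}$.

Soundness and Lemma 11 hold for arbitrary edge weights. For rational input, we may therefore replace each length by a rational number within a factor $1+\varepsilon$ of it, so that all arithmetic is on numbers of polynomial bit length. Rescaling $\varepsilon$ by a constant completes the proof. ∎
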